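\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=2cm,top=3cm,bottom=2cm]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cZ{\mathcal{Z}}
\def\ve{\varepsilon}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Embedded minimal tori of finite total curvature have three ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that a complete embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends. This is the genus one case of the Hoffman--Meeks conjecture. Together with a theorem of Costa, it shows that the Costa--Hoffman--Meeks tori are the only such surfaces. The surface is deformed, along with one of the two regions it bounds, through minimal tori with a translational period, until it breaks up into planes and catenoids. A mirror symmetry found near this limit is carried back to the original surface, where it rules out four or more ends.
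\end{abstract}

\noindent\hspace*{2ex}2020 {\it Mathematics Subject Classification}: 53A10, 53C42

\noindent\hspace*{2ex}{\it Keywords:} Minimal surfaces, finite total curvature, Hoffman--Meeks conjecture, flux.

\section{Introduction}

Complete minimal surfaces of finite total curvature in $\R^3$ are given by meromorphic data on compact Riemann surfaces, and ends can often be added to them without changing the genus. Ribaucour transformations are one way of doing so. Corro, Ferreira and Tenenblat \cite{CFT} showed that they create embedded planar ends, and Mart\'\i nez, Roitman and Tenenblat \cite{MRT} reduced them to a Riccati equation that makes sense in any topology. From the catenoid one obtains in this way surfaces of genus zero with arbitrarily many embedded ends. These surfaces intersect themselves, and the basic question is how many ends an {\sl embedded} surface of a given genus can have.

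Hoffman and Meeks conjectured that the number of ends is at most the genus plus two, see \cite{HK,MPR2}. L\'opez and Ros \cite{LR} proved this for genus zero in 1991. Meeks, P\'erez and Ros \cite{MPR2} proved that some bound exists for each genus. In genus one, Costa \cite{Co} classified the surfaces with three ends, and Ros \cite{R1} showed that those with a given number $k\geq5$ of ends form a compact space. To our knowledge the conjecture has remained open in every positive genus; a recent account is \cite{P}.

In this work we settle it in genus one (Theorem \ref{main}):
\begin{quote}
{\it A complete embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends.}
\end{quote}
No symmetry or nondegeneracy is assumed. With Costa's theorem, this completes the classification in genus one.

The idea is to keep only one of the two regions bounded by the surface, and to regard it as an abstract flat manifold. One generator of the homology of the torus bounds in this region and must have no period. The other is allowed to acquire one. The period problem then becomes holomorphic, so that the flux along the first generator can be changed at will, while the maximum principle preserves the flat region. When the horizontal part of this flux tends to zero, the torus becomes a ring of planes joined by catenoids, and close to this limit it has a vertical plane of symmetry. Different symmetric solutions can be told apart by the way their ends lie on the curves of symmetry. Hence they never collide, and the symmetry survives all the way back. For four or more ends, the curves of symmetry are then forced to cross each other.

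Several ideas come from earlier work. The deformation of \cite{LR} was applied to surfaces bounding immersed regions by Ros \cite{R2}, see also \cite{CR}. The scheme of proving that a flux map is open and proper and then examining it near a limit made of catenoids is that of Meeks, P\'erez and Ros \cite{MPR1}. The balancing equations at the limit are a variant of those of Traizet \cite{T}. The argument that real solutions stay real because a discrete invariant separates them is taken from the work of Eremenko and Gabrielov \cite{EG} on rational functions.

The paper is divided as follows. Section \ref{domains} studies minimal surfaces that bound flat manifolds. In section \ref{space} we introduce the space of tori to be deformed and describe its degenerations. Section \ref{symmetry} contains the symmetry theorem and the classification. Two examples are given in section \ref{examples} and some final remarks in section \ref{remarks}.

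\section{Minimal surfaces that bound flat domains}\label{domains}

\subsection{Surfaces of finite type}

Let $\Phi=(\Phi_1,\Phi_2,\Phi_3)\not\equiv0$ be meromorphic $1$-forms on a compact Riemann surface with $\sum\Phi_j^2=0$. Removing a finite set of {\sl punctures} that contains the poles and the zeros of $\Phi$, we obtain a {\sl surface of finite type}, minimally immersed by $X=\Re\int\Phi$. We allow $X$ to be multivalued. The {\sl period} and the {\sl flux} of a closed curve are the real and imaginary parts of $\oint\Phi$. If the surface is not flat, then
$$
\Phi=\Big(\tfrac12(g^{-1}-g),\ \tfrac i2(g^{-1}+g),\ 1\Big)\,dh,
$$
where $g$ is the stereographic projection of the unit normal $N$. The second fundamental form is denoted by $A$.

In a coordinate $\zeta$ centered at a puncture, $\Phi=(v+O(\zeta))\,\zeta^{j}\,d\zeta/\zeta$ with $v\neq0$. The puncture is a {\sl finite point} if $j>0$ and an {\sl end} if $j\leq0$, and its {\sl multiplicity} is $\ell=|j|$. An end of multiplicity zero has a nonzero period, because $v$ is a null vector. An end of multiplicity one without period is called {\sl embedded}. It is the graph of a function $Q\log r+b+O(1/r)$ over a plane, and its flux is normal to that plane and has length $2\pi|Q|$, see \cite{S}. The number $Q$ is its {\sl growth}.

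\subsection{Domains and barriers}

\begin{defi}{\rm
A {\sl domain} is a connected $3$-manifold with boundary $W$, with charts in $\R^3$ whose changes of coordinates are translations, such that:
\begin{itemize}
\item $\partial W$ is a minimal surface, which we orient by the inner normal;
\item no point of the {\sl frontier} of $W$ (the metric completion minus $W$) is a smooth boundary point of a coordinate open set $U\subset W$ at which the mean curvature vector of $\partial U$ is nonzero and points out of $U$.
\end{itemize}
The {\sl kernel} of $W$ is the kernel of $H_1(\partial W;\Z)\to H_1(W;\Z)$.}
\end{defi}

The second condition is empty if $W$ is complete, and its analogue at points of $\partial W$ is the maximum principle. So we can {\sl sweep} in a domain. That is, let a family of compact surfaces move in the direction of their nonzero mean curvature vectors. If it starts in $W$, and the boundary curves stay in $W$ or slide along $\partial W$, then the whole family lies in $W$, since there can be no first contact with $\partial W$ or the frontier. Flat discs may also be used, after bending them slightly.

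When $|u||A|+|\nabla u|$ is small, the normal graph of a function $u$ over $\partial W$ has mean curvature
\begin{equation}\label{H}
2H=\Delta u+\frac{|A|^2u}{1-|A|^2u^2/2}
+O\big(|u||A||\nabla^2u|+|A||\nabla u|^2+|u||\nabla A||\nabla u|+|\nabla u|^2|\nabla^2u|\big).
\end{equation}
A {\sl half-ball} at $p\in\partial W$ is a metric ball that is isometric to the part of a round ball on one side of a disc of $\partial W$. The round part of its boundary is a {\sl hemisphere}.

Suppose that open subsets of the boundaries of domains $W_n$ converge smoothly to a connected surface $S$. We call the convergence {\sl thick} if there are half-balls of a fixed radius at points converging to a point of $S$. There is then a collar of fixed width over a small disc $D_0\subset S$, and in fact over any compact set. To see this, take a large compact region $D\supset D_0$ and a function $\psi$ that is positive inside $D$, zero on $\partial D$, and without critical points outside $D_0$. For large $\beta$ and small $t$, \eqref{H} allows us to sweep with the graphs of $t(e^{\beta\psi}-1)$ over $D\setminus D_0$.

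In this situation consider, for $\ve>0$, the points of $W_n$ that are joined to a fixed point of the collar by a path of length less than $1/\ve$ along which round balls of radius $\ve$ embed. These sets are covered by boundedly many such balls, so a subsequence converges for every $\ve$. The union of the limits, with $S$ attached as its boundary, is the {\sl limit domain}. It is indeed a domain: a surface touching its frontier in the forbidden way could be swept a fixed distance further in every $W_n$. Compact subsets of the limit are present in $W_n$ for large $n$. In particular, a class in the kernel of the limit is in the kernel of $W_n$.

The first lemma is a version of the halfspace theorem of \cite{HM}.

\begin{lem}\label{plane}
Let $W$ be a domain whose boundary is a plane, or a connected $\ell$-fold covering of a punctured plane. Then $\ell=1$ and the interior of $W$ is an open slab or halfspace.
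\end{lem}

\begin{proof}
We use cylindrical coordinates centered at the puncture. There is a collar of some height $t$ over $r=1$. For $0<\tau\leq t$ and small $\alpha>0$, the graphs of
$$
u=\tau(r^\alpha-\ve^\alpha)\quad(\ve\leq r\leq1),\qquad u=\tau(r^{-\alpha}-\ve^{\alpha})\quad(1\leq r\leq1/\ve)
$$
have upward mean curvature, because $ru'/\sqrt{1+u'^2}$ has positive derivative. Sweeping with them, and letting first $\ve$ and then $\alpha$ tend to zero, we find in $W$ the $\ell$-fold covering of $\{r>0,\ 0<x_3<t\}$. Now take a small $\delta$ and sweep with
$$
x_1=c+x_2^2-\tfrac12(x_3-t/2)^2,\qquad |x_2|,\,|x_3-t/2|\leq\delta,\qquad -2\delta^2\leq c\leq\delta^2/4 .
$$
The first of these surfaces and all their boundaries avoid the axis, and they cover a neighborhood of $(0,0,t/2)$. Thus a loop around the axis closes up in $W$. So $\ell=1$, and the same argument at other heights shows that $W$ contains the slab $0<x_3<t$.

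Take the largest such slab. If a point of its upper face were interior to $W$, the second family of graphs, centered at that point and started just below the face, would give a larger slab.
\end{proof}

We say that two graphs in $\partial W$ over the same plane region {\sl face each other} if they are joined in $W$ by the segments orthogonal to the plane.

\begin{lem}\label{face}
There is $\eta>0$ with the following property. Let two discs of $\partial W$ be graphs over $\{r<1\}$ of functions with $C^1$ norm less than $\eta$. If they face each other over $\{r<1/4\}$, then they do so over $\{r<1/2\}$.
\end{lem}

\begin{proof}
Sweep with the parts of the surfaces $r=t+10x_3^2$, $1/5\leq t\leq1/2$, that lie between the graphs. Their mean curvature vectors point away from the axis. The two graphs cannot meet during the sweep, since their inner normals are almost opposite.
\end{proof}

\subsection{Limits and ends}

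\begin{pro}\label{limit}
Let $C$ be a nonflat surface of finite type that is a limit of open subsets of the boundaries of domains $W_n$. Then:
\begin{enumerate}
\item The convergence is thick.
\item Every finite point of $C$ has multiplicity one and is the center of a half-ball of the limit domain.
\item After adding these points, the limit domain $W_C$ is complete, $C$ has a collar of uniform width in it, and $\pi_1(C)\to\pi_1(W_C)$ is onto.
\end{enumerate}
\end{pro}

\begin{proof}
Since $C$ is parabolic and not flat, any large compact region $D\subset C$ is unstable. Let $\varphi_1\geq0$ be its first Dirichlet eigenfunction for $\Delta+|A|^2$. By the Hopf lemma, $\varphi=\varphi_1+\ve\varphi_1^2$ satisfies $\Delta\varphi+|A|^2\varphi>0$ up to $\partial D$ if $\ve$ is small. So we can sweep in $W_n$ with the graphs of $t\varphi$ for $t\leq t_0$, where $t_0$ does not depend on $n$. This proves 1.

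Near a finite point $x$ put $r=|X-X(x)|$. Then $\Delta r\geq1/r$, and $r|A|+r^2|\nabla A|\to0$ at $x$. By \eqref{H} we can sweep with the graphs of $t(r-\ve)$ over $\{\ve\leq r\leq r_0\}$, for $t$ up to a bound independent of $\ve$. Hence the blow-ups of the limit domain at $x$ are thick. By Lemma \ref{plane}, $x$ has multiplicity one and there is a hemisphere around $x$. Sweeping with smaller concentric hemispheres gives 2.

On an end of multiplicity $\ell$ put $R=|\zeta|^{-\ell}$, $L=-\log|\zeta|$ and $\psi=\log L$. Then
$$
-\Delta\psi\asymp R^{-2}L^{-2},\qquad|\nabla^j\psi|=O(R^{-j}L^{-1}),\qquad|\nabla^{j-1}A|=O(|\zeta|R^{-j})\qquad(j=1,2).
$$
Fix a large $\psi_0$ and let $u=t(1-\ve(\psi-\psi_0))$, with $0<t,\ve\leq1$, on the compact set where $\psi\geq\psi_0$ and $u\geq0$. The positive term $\Delta u$ dominates the error in \eqref{H}. Sweeping with these graphs and letting $\ve\to0$, we extend the collar over the compact part to the whole end. As $C$ has bounded curvature, it follows that it has an embedded collar of some width $t_1$ in {\sl every} domain whose boundary is $C$, where $t_1$ depends only on $C$.

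Suppose that the frontier of such a domain is nonempty, at distance $d\geq t_1$ from $C$. Fix $\ve$ much smaller than $t_1$. There is a path to the frontier of length less than $d+\ve/2$ that begins with the normal segment of length $t_1$ at some $p\in C$. The translate $C+\ve N(p)$ is a small normal graph over $C$, so by changing the collar we obtain a domain bounded by this translate. Its frontier is at distance less than $d-\ve/2$ from the boundary. Repeating this contradicts $d\geq t_1$. Thus the domain is complete.

Finally, take the covering of $W_C$ defined by the image of $\pi_1(C)$. One of its boundary components is a copy of $C$. Any other could be deleted and regarded as frontier, so there is none, and the covering is trivial.
\end{proof}

In the rest of this section $W$ is a complete domain whose boundary $C$ is a nonflat surface of finite type. The radii of the balls in $W$ tangent to a compact part of $C$ are bounded, since $C$ does not lie locally on one side of a tangent plane. The {\sl inner growth} of an embedded end is its growth in the direction of the inner normal.

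\begin{pro}\label{ends}
An end of $C$ of multiplicity $\ell\geq1$ is of one of two kinds.
\begin{itemize}
\item It is {\sl open}: it is embedded, $W$ contains all points of $\R^3$ on its inner side outside some ball, and its inner growth is positive.
\item It is {\sl paired}: it faces another end, which has the same multiplicity and the opposite normal. If these ends are embedded, the sum of their inner growths is at most zero.
\end{itemize}
\end{pro}

\begin{proof}
Let $E$ be the end, let $R=|\zeta|^{-\ell}$, and let $\rho(p)$ be the largest radius of a half-ball at $p$. Suppose first that $\rho/R$ does not tend to zero on $E$. Then some blow-downs of $E$ are thick. By Lemma \ref{plane}, $\ell=1$ and there are arbitrarily large hemispheres whose boundaries go around $E$. In particular $E$ has no period, and sweeping with concentric hemispheres gives the required region. If the inner growth were not positive, large flat discs parallel to $E$, brought in from infinity, would first touch $C$ at an interior point. For growth zero we use here that $E$ has points on both sides of its asymptotic plane.

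Suppose now that $\rho/R\to0$. By Lemma \ref{plane}, near a far point $p\in E$ the domain $W/\rho(p)$ is close to a slab of width one, and the largest half-ball at $p$ touches $C$ at a point $q$ near its top. As $p$ diverges so does $q$, by the bound on tangent balls. The point $q$ is not on an open end. Otherwise the segment $pq$ would cross a fixed hemisphere of that end far from $q$, and the half-ball would contain the boundary of this hemisphere. Nor is $q$ on an end of multiplicity zero. The collar of such an end contains closed geodesics of fixed length parallel to it, and these would lie in the half-ball, if $\rho(p)\to\infty$, or else in the limit slab. So $q$ lies on an end of the same kind as $E$, and the slabs seen from $p$ and from $q$ coincide. Thus the two ends face each other, which gives a diffeomorphism between them commuting with the projection to the plane. The inequality holds because their distance is positive.
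\end{proof}

\subsection{Deformations}

\begin{lem}\label{open}
Suppose that the ends of $C$ are embedded and horizontal. Let $C'$ be a surface with nearby Weierstrass data and embedded horizontal ends, whose periods vanish on the kernel of $W$. If the sum of the inner growths of $C'$ is at most zero for each pair of paired ends, then $C'$ bounds a complete domain with the same kernel and the same pairs.
\end{lem}

\begin{proof}
By Proposition \ref{ends} and the bound on tangent balls, $W$ consists of a compact part $W_0$, the regions between paired ends, and the regions over open ends. Identify large compact parts of $C$ and $C'$. The form $\Re\,\Phi'-\Re\,\Phi$ is small and closed and has no periods on the kernel, so it extends to a small closed form $\beta$ on $W_0$. Then $dX+\beta$ defines a new flat structure on $W_0$, with the compact part of $C'$ in its boundary.

The distance between two paired ends of $C$ is $c\log r+b+O(1/r)$ with $c\geq0$, and $b>0$ if $c=0$ because of the uniform collar. For $C'$ the constants are close to these and $c\geq0$ still holds. So the new ends are disjoint, and we attach to $W_0$ the regions between them and the regions over the open ends.
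\end{proof}

The next result is the form of the theorems of \cite{LR,R2} that we need.

\begin{teo}\label{LR}
If the ends of $C$ are embedded and horizontal and its flux is vertical on the kernel of $W$, then $C$ is a catenoid.
\end{teo}

\begin{proof}
The surfaces $C_t$ with data $(tg,dh)$, $t>0$, have embedded ends with the same growths, and no periods on the kernel $K$ of $W$. The set of $t$ for which $C_t$ bounds a complete domain with kernel contained in $K$ is open by Lemma \ref{open} and closed by Proposition \ref{limit}. So it contains every $t>0$.

Suppose that $g$ has a zero of order $j$ at a point of $C$, or at an end of growth zero, in which case $j\geq2$. As $t\to\infty$, rescalings of $C_t$ near that point converge to the surface $g=\zeta^j$, $dh=c\,\zeta^jd\zeta$, or $dh=c\,\zeta^{j-2}d\zeta$, respectively. It bounds a complete domain by Proposition \ref{limit}. But it has exactly one end of multiplicity greater than one, against Proposition \ref{ends}. Poles of $g$ are treated by letting $t\to0$. Hence $dh$ has simple poles at the ends and no zeros, so $C$ is a sphere with two ends and $g$ has degree one.
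\end{proof}

\section{A space of minimal tori and its degenerations}\label{space}

\subsection{Admissible tori}

Fix $k\geq4$ and put $m=\lfloor k/2\rfloor$. Consider surfaces of finite type $M=T\setminus\{p_1,\dots,p_k\}$, where $T$ is a torus, $\Phi$ has a double pole at each $p_j$, and $g(p_j)$ is $\infty$ for odd $j$ and $0$ for even $j$. For $i\leq m$ we call $p_{2i-1}$ a {\sl floor} and $p_{2i}$ its {\sl ceiling}. If $k$ is odd, $p_k$ is the {\sl top}.

Let $\gamma_j$ be a small positive loop around $p_j$, and let $K_0\subset H_1(M;\Z)$ be generated by the classes $\gamma_{2i-1}+\gamma_{2i}$. A {\sl marking} is a class $a\in H_1(M;\Z)$, given modulo $K_0$, that is primitive in $H_1(T;\Z)$. We put $K=K_0+\Z a$.

The marked surfaces form a complex manifold $\cM$ of dimension $2k$. Indeed, the pointed torus has $k$ moduli, and the divisors of $dh/g$ and $g\,dh$ are $2D-2\sum_{j\text{ even}}p_j$ and $2D'-2\sum_{j\text{ odd}}p_j$. Here $D$ and $D'$ are effective of degrees $m$ and $k-m$, each subject to one condition by Abel's theorem, and there are two constant factors. The period map
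$$
\cP=\Big(\text{residues of }dh/g,\ \ \text{residues of }g\,dh,\ \ \text{residues of }dh,\ \ \oint_a\Phi\Big)
$$
is holomorphic and takes values in a space of dimension $(m-1)+(k-m-1)+(k-1)+3=2k$. It is defined locally, after choosing a representative of $a$.

\begin{defi}{\rm
We say that $M\in\cM$ is {\sl admissible} if:
\begin{itemize}
\item its ends are embedded and their upward growths $Q=(Q_1,\dots,Q_k)$, whose sum is zero, satisfy
\begin{equation}\label{Q}
Q\neq0,\qquad Q_{2i-1}\leq Q_{2i},\qquad\text{and, if $k$ is odd,}\quad Q_{2i}\geq-Q_k\qquad(i\leq m);
\end{equation}
\item $\oint_a\Phi=i\,(s,0,2\pi f)$ with $s>0$ and $f\in\R$;
\item $M$ bounds a complete domain with kernel contained in $K$, in which each floor is paired with its ceiling.
\end{itemize}}
\end{defi}

By Lemma \ref{open}, the third condition is open among the surfaces that satisfy the first two. The second condition gives
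\begin{equation}\label{periods}
\oint_a dh/g=is,\qquad\oint_a g\,dh=-is .
\end{equation}

\begin{pro}\label{embedded}
After an isometry of $\R^3$, a complete embedded minimal surface $M$ of finite total curvature, genus one and $k$ ends is admissible.
\end{pro}

\begin{proof}
The ends are embedded and parallel. Make them horizontal and number them from the bottom up. Then $Q_1\leq\dots\leq Q_k$, and $Q\neq0$ by the maximum principle. Turning $M$ upside down if necessary, $Q_k\geq-Q_1$, so \eqref{Q} holds.

Let $W$ and $W'$ be the closures of the components of $\R^3\setminus M$, where $W$ contains the region between the first two ends. By the Mayer--Vietoris sequence, $H_1(M)$ is the direct sum of their kernels $K$ and $K'$. The first contains $K_0$. The second contains the group $K_0'$ generated by $\gamma_1$ and the classes $\gamma_{2i}+\gamma_{2i+1}$. Since $K_0+K_0'$ is generated by all the $\gamma_j$, we have $H_1(T)=K/K_0\oplus K'/K'_0$. The intersection form vanishes on each summand, so each has rank one. A generator $a$ of $K/K_0$ is a marking. Its flux is not vertical by Theorem \ref{LR}, and we finish by a rotation about the vertical axis.
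\end{proof}

\subsection{Degenerations}

Let $M_n=\partial W_n$ be admissible tori with the same growths $Q$ and with $s_n$ bounded. We assume that
\begin{equation}\label{lower}
\text{the fluxes of all curves in $M_n$ homologous to $a$ in $T_n$ are bounded away from zero.}
\end{equation}
Let $G=G(M)$ be the average of the vertical flux over the closed geodesics in the class $a$ of the flat torus $T$. It is continuous in $M$, and differs from the vertical flux of any of these geodesics by at most $c_0=2\pi\sum|Q_j|$.

We pass to subsequences without comment, and use the standard description of limits of meromorphic functions and forms, see \cite{FP,BCGGM}. The pointed tori with their Gauss maps converge to a stable map on a nodal curve. This curve consists of a {\sl core}, which is a torus or a {\sl ring} of spheres, and of {\sl trees} of spheres attached to the core. Each component $C$ has a {\sl scale} $r_n(C)>0$ such that $\Phi_n/r_n(C)$ converges and makes $C$ a surface of finite type. Its punctures are the nodes and the points $p_j$ on it, and a flat sphere has at least three of them. Away from the boundary of the annulus that shrinks to a node, $\Phi_n$ is uniformly close, in relative terms, to $v_n\zeta^{\ell}d\zeta/\zeta$ for some integer $\ell\geq0$, the {\sl multiplicity} of the node. If $\ell\geq1$, the node is an end of one component and a finite point of the other, whose scale is infinitely larger. If $\ell=0$, it is an end of both and the scales are comparable.

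Nodes outside the ring will be called {\sl tree nodes}. The loop around a tree node has no period, so $\ell\geq1$. Its flux is vertical and equal to $2\pi$ times a sum of some $Q_j$, so it takes only finitely many values.

To {\sl ascend} from an end of positive multiplicity is to cross the node there and, as long as the component reached is flat, to go on through one of its ends of positive multiplicity. An ascent stops when it arrives at some $p_j$.

\begin{lem}\label{ascent}
An ascent from a paired end of a nonflat component meets only flat components. The parts of $M_n$ met in ascending from two paired ends face each other, away from the other nodes.
\end{lem}

\begin{proof}
Suppose that an ascent from an end $E$ reaches a finite point of a nonflat component. By Proposition \ref{limit}, that node has multiplicity one and $W_n$ contains a hemisphere around it. Sweep with smaller hemispheres through the annulus of the node. If the component below is flat, it is thick, and sweeping with flat discs shows that its limit domain is a halfspace. So this component is a plane and there are hemispheres around its finite points. Continuing downwards, we find that $E$ is open.

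For the second statement, take a narrow sector issuing from the nonflat component, in a direction that avoids the finitely many other nodes. The two ascents are almost parallel graphs over it, and their distance at radius $R$ is a small multiple of $R$. So Lemma \ref{face} applies successively at all radii. At each of these scales it then applies along every path that avoids the nodes.
\end{proof}

A component that is a catenoid will be called a {\sl tube} if its ends are open, and a {\sl hole} if they are paired. The inner growths are positive for a tube and negative for a hole.

\begin{pro}\label{degen}
All nodes have multiplicity one, all flat components are horizontal planes, and all nonflat spheres are vertical catenoids. Those in the trees have scale $\asymp1$. Moreover, one of the following holds.
\begin{enumerate}
\item[(a)] The core is a nonflat torus of scale $\asymp1$, the class of $a$ in it is constant, $G(M_n)$ is bounded and $s_n\not\to0$. If there are no nodes, then $M_n$ converges in $\cM$ to an admissible torus.
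\item[(b)] The core is a ring that contains a catenoid, and the loops around its nodes are homologous to $\pm a$ in $T_n$. If $G(M_n)$ is bounded, then $s_n\to0$ and all catenoids have scale $\asymp1$.
\end{enumerate}
\end{pro}

\begin{proof}
{\sl Step 1. Tree nodes have multiplicity one.} Otherwise some sphere $C$ in a tree has exactly one puncture of multiplicity greater than one. If $C$ is not flat, this contradicts Propositions \ref{limit} and \ref{ends}. If it is flat, then $\Phi=v\,\omega$ with $v$ a constant null vector. As there are no periods, $\omega$ has no residues. So $\omega=d\phi$ for a rational function $\phi$ with exactly one critical point, which is impossible.

It follows that the flat spheres in the trees are planes. The core is not a flat torus: on it $\omega$ would have no zeros, hence no poles, and no nonzero class of $T_n$ could have period zero. Consider next a flat sphere of the ring. If both ring nodes are ends, then $\omega$ has no zeros, so both have multiplicity zero. Otherwise $\omega$ has no residues and $\phi$ has no critical points besides these nodes. They then have the same multiplicity $\ell\geq1$, and $\phi$ takes different values at them.

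\smallskip
{\sl Step 2. A ring has a node of positive multiplicity.} Suppose not. All its components then have the same scale $r_n$. In the limit, the loop $c$ around the $i$-th node has $\oint\Phi=V+iF_i$, a nonzero null vector. The period $V$ and the horizontal part of $F_i$ do not depend on $i$, and $F_i\perp V$, $|F_i|=|V|$. A curve $\gamma$ going straight around the ring satisfies
$$
\oint_\gamma\Phi_n=r_nL_n\Big(i\sum\theta_i(V+iF_i)+o(1)\Big),\qquad L_n\to\infty,\quad\theta_i\geq0,\quad\sum\theta_i=1 .
$$
Write $a=j'\gamma+jc$ in $H_1(T_n)$. As $a$ has no period, $j'\neq0$, $j/(j'L_n)\to0$ and $\sum\theta_iF_i=0$. So the $F_i$ are vertical and not all equal. Their differences come from sums of growths, whence $r_n\not\to0$. Since $V$ is horizontal, $s_n\sim|j'|\,r_nL_n|V|\to\infty$, a contradiction.

\smallskip
{\sl Step 3. The shape of a bad ring.} Call a node {\sl bad} if it has positive multiplicity and either this exceeds one or its loop is not a multiple of $a$ in $H_1(T_n)$. Only ring nodes can be bad. Suppose that one is. By Step 1, going down from it through flat spheres we reach a bad end $E$ of a nonflat component $C$. This end is not open, so it is paired with an end $E'$. Loops that face each other have the same multiplicity and are homologous in $W_n$, and the kernel of $W_n$ lies in $K$. Hence $E'$ is bad too, and it is the other ring node of $C$.

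Ascend along the ring from $E$ and from $E'$. By Lemma \ref{ascent} and Step 1, we reach flat spheres $P$ and $P'$ on each of which both ring nodes are finite points. They are distinct, having opposite normals. We may assume $r_n(P)=O(r_n(P'))$. Then $P$ faces the ascent from $E'$, seen at the scale $r_n(P)$. A small loop around the second ring node of $P$ faces a loop that must surround a second bad node. Thus $P$ faces $P'$ and their scales are comparable.

Going down on the other side of $P$ we reach a nonflat component $C'$, to which the same argument applies. Since $P$ faces only $P'$, the ring is $C,\dots,P,\dots,C',\dots,P',\dots$, where the dots stand for flat spheres of intermediate scales. In particular, by Step 2, no node has multiplicity zero, whether or not there are bad nodes.

\smallskip
{\sl Step 4. Components with vertical flux.} Let $C$ be a nonflat component whose ends are embedded and have vertical flux. These ends are horizontal. This is clear if the growth is not zero. Otherwise the end is paired, and it ascends through flat components to some $p_j$. By Theorem \ref{LR}, if the flux is also vertical on the kernel of $W_C$, then $C$ is a vertical catenoid. This applies to every nonflat sphere in a tree. Its scale is comparable to a nonzero sum of growths, hence to $1$.

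\smallskip
{\sl Step 5. There are no bad nodes.} In the situation of Step 3, join $C$ to $C'$ through $P$ by an arc of length $O(r_n(P))$. Together with the arc facing it, it bounds a strip in $W_n$. By the statement on $\pi_1$ in Proposition \ref{limit}, we can close up the two arcs inside $C$ and $C'$ to a curve that is contractible in $W_n$. This curve goes once around the ring, so it is $\pm a$ in $T_n$. By ascent, $P$ and $P'$ are horizontal. The two arcs have opposite directions and opposite normals, so their contributions to the flux $\int N\times dX$ add up. Therefore $s_n\asymp r_n(P)$.

Thus the scales in the ring are bounded and those of $C$ and $C'$ tend to zero. At any puncture of a ring component other than a ring node, the flux of $M_n$ tends to zero, so it is zero. No tree is attached at a finite point, since going down from there would lead to a catenoid of scale $o(1)$. The remaining ends of $C$ and $C'$ have growth zero and are therefore paired. By Lemma \ref{ascent}, these ends and those of $P$ and $P'$ ascend, two by two, to a floor and its ceiling.

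No end of a hole ascends to such a floor or ceiling, for its other end would ascend to the other one, and the nodal curve would contain a second cycle. No end of a tube does either, for then the inner growths of the pair would have a positive sum. So the trees contain no catenoids and $Q=0$, against \eqref{Q}.

\smallskip
{\sl Step 6. Conclusion.} Suppose that the core is a torus $C$. By Step 4 the kernel of $W_C$ contains a class with nonvertical flux. This class is in the kernel of $W_n$, so it determines $a$ up to sign, and $r_n(C)=O(s_n)$. By \eqref{lower}, $r_n(C)\not\to0$. This gives the first part of (a).

If there are no nodes, the same class determines the marking, and $M_n\to C$ in $\cM$. Ends paired in $W_C$ are paired in $W_n$, by Lemma \ref{face}. So if a floor were not paired with its ceiling in $W_C$, both would be open and would have positive inner growth, against \eqref{Q}. Hence $C$ is admissible.

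Suppose that the core is a ring. Its component of least scale has two ends, so it is not flat. Assume that a nonflat component of the ring has an end with nonvertical flux, and hence with a nonvertical normal. Its scale is $O(s_n)$ and does not tend to zero, by \eqref{lower}. Then the fluxes at all nodes are bounded, so by Step 4 no nonflat component has scale tending to infinity. An ascent from that end therefore reaches some $p_j$ through flat components, which is absurd. So Step 4 applies to all nonflat components. The scale of a catenoid in the ring is comparable to its flux and infinitely larger than $s_n$, which gives (b).

In both cases, going down from a flat component we reach a horizontal end, so the component is horizontal.
\end{proof}

\subsection{The period map is open}

The number $f$ depends on the representative of $a$, and fixing it does not obviously bound $G$, because the ends might travel around the torus. We deal with this first. Let $\cF$ be the set of admissible tori with given growths $Q$ and with either
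\begin{enumerate}
\item[(i)] $s=s_0$; or
\item[(ii)] $s\leq s_0$ and $f\in f_0+\sum\Z Q_j$, where $Q$ is rational and $f_0$ is irrational.
\end{enumerate}
In both cases \eqref{lower} holds for every sequence in $\cF$.

\begin{lem}\label{bounded}
Every point of $\cF$ lies in a closed subset $\cF_0$ on which $G$ is bounded and which contains, with each of its points, all nearby points of $\cF$ with the same $f$.
\end{lem}

\begin{proof}
A sequence with $|G|\to\infty$ falls under case (b). Hence there is $G_0$ such that, for $|G|\geq G_0$, the set $|g|=1$ contains no critical point of $g$ and consists of the waists of the catenoids. Let $\Lambda$ be the largest absolute value of the vertical flux of its components. Then $\Lambda$ is continuous, it is locally constant when $f$ is fixed, and it differs from $|G|$ by at most $c_0$. For large $\Lambda_0$ we take $\cF_0=\{|G|\leq G_0\}\cup\{|G|\geq G_0,\ \Lambda\leq\Lambda_0\}$.
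\end{proof}

\begin{teo}\label{isolated}
An admissible torus is isolated in its fiber of $\cP$. Hence $\cP$ is finite and open near it.
\end{teo}

\begin{proof}
Take $\cF_0$ as in case (i), and suppose that the set $\cZ$ of points of $\cF_0$ that are not isolated in their fibers is nonempty. It is closed, by the semicontinuity of the dimension of the fibers, and it contains the germ of the fiber at each of its points.

Write $T=\C/(\Z+\tau\Z)$, with coordinate $z$ and $\oint_adz=1$. At each $p_j$ one of the forms $dh/g$ and $g\,dh$ has a double pole. Let $\Pi$ be the product of the $k$ leading coefficients of these poles. It is holomorphic and nowhere zero on $\cM$.

We claim that $\Pi\to0$ along any sequence in $\cZ$ with no convergent subsequence. Such a sequence falls under case (a) and has nodes. Let $\delta_n(C)$ be the size of a component $C$ in the coordinate $z$. The coefficient at a point $p_j\in C$ is $\asymp r_n(C)\delta_n(C)$. Crossing a node away from the torus multiplies $\delta_n$ by some $\ve_n\to0$ and $r_n$ by $\ve_n^{\pm1}$, so all the coefficients are bounded. A last component of a tree cannot be a plane, as it would have at most two punctures. So it is a catenoid of scale $\asymp1$ containing some $p_j$, and that coefficient tends to zero. This proves the claim.

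Thus $|\Pi|$ attains its maximum over $\cZ$ on a compact set $\cZ_1$. By the maximum principle, $\cZ_1$ also contains the germ of the fiber at each of its points. Maximize $|e^{2\pi i\tau}|^2+\sum_{j>1}|\wp(p_j-p_1)|^2$ on $\cZ_1$. On the germ at a maximum point, $\tau$ and all $p_j-p_1$ are constant. Then $dh$ is constant, being determined by its residues and its integral over $a$. So the divisor of $g$ is constant, and $g$ itself is constant by \eqref{periods}. The germ is a point, which is a contradiction.
\end{proof}

\section{Symmetry and classification}\label{symmetry}

We say that $(Q,f_0)$ is {\sl generic} if $Q$ is rational, $f_0$ is irrational, the inequalities \eqref{Q} are strict, and the following holds. Let $I_1,\dots,I_l$ be disjoint nonempty sets of indices whose union is not everything, and let $c_i=\sum_{j\in I_i}Q_j$. Then $c_i\neq0$, and $\sum_{i<i'}c_ic_{i'}\neq0$ if $l\geq2$. Generic data are dense among those satisfying \eqref{Q}.

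Until Theorem \ref{sym} we fix generic data and a set $\cF_0$ as in case (ii). The values of $f$ are now discrete, so $\cF_0$ is open and closed in $\cF$.

\subsection{The limit configurations}

Consider a plane in the limit of a sequence of $\cF_0$, with affine complex coordinate $w$ and finite nodes $w_j$. The forms $dh_n$ have simple poles, fixed residues and bounded integrals over the geodesics in the class $a$. Hence they converge on this plane, without rescaling, to $\pm\xi$, where
$$
\xi=\sum_j\frac{c_j\,dw}{w-w_j}.
$$
We choose the sign so that the {\sl charges} $c_j$ are inner growths. One of the forms $dh_n/g_n$ and $g_ndh_n$ converges after rescaling to $dw$, so the other converges after rescaling to $\xi^2/dw$. Since these forms have no residues on $T_n$, the numbers
\begin{equation}\label{force}
F_j=\mathop{\rm Res}_{w_j}\frac{\xi^2}{dw}=2c_j\sum_{l\neq j}\frac{c_l}{w_j-w_l}
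\end{equation}
vanish at the tree nodes. Moreover,
\begin{equation}\label{virial}
\sum_jF_j=0,\qquad\sum_jw_jF_j=2e,\qquad\text{where}\quad e=\sum_{j<l}c_jc_l .
\end{equation}

\begin{lem}\label{proper}
On every plane two of the finite nodes are ring nodes. The map $s:\cF_0\to(0,s_0]$ is proper.
\end{lem}

\begin{proof}
If at most one finite node is a ring node, then all $F_j$ vanish and $e=0$. There are at least two finite nodes. Up to a common sign, the charge at a tree node is the sum of the growths of the ends lying beyond it, and the charge at a ring node is irrational. So $e=0$ contradicts genericity.

In case (a) there are therefore no planes. All components then have comparable scales, so there are no nodes and the sequence converges. In case (b) we have $s_n\to0$.
\end{proof}

Suppose from now on that $s_n\to0$. By Lemma \ref{proper} all planes lie in the ring and the end of each is one of the $p_j$. Planes and catenoids alternate in the ring. Any other catenoid, which we call a {\sl leaf}, has one end attached to a plane, and its other end is one of the $p_j$.

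By Lemma \ref{ascent}, a hole joins a floor to its ceiling. Each floor and its ceiling are joined by at least one hole, for otherwise both would have positive inner growth. They are not joined by two. These would form the ring, and the vertical strip between them would give a class of the kernel that crosses $a$, as in Step 5 above. We call a floor, its ceiling and their hole a {\sl storey}. The ring enters each storey through one tube and leaves it through another. If $k$ is odd, the top is either the end of a plane of the ring, which carries just two tubes, or the end of a tube which is a leaf standing on a ceiling. No other tube is a leaf.

Let a plane of a storey carry a hole of charge $-h$ and tubes of charges $c_j>0$ with sum $S$. As the inner growths of the floor and the ceiling have negative sum, $S<2h$. Therefore
\begin{equation}\label{sign}
2e=S^2-\sum c_j^2-2hS<0\quad\text{on the planes of the storeys},\qquad e>0\quad\text{on the plane of the top}.
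\end{equation}

\begin{lem}\label{real}
Place the ring nodes of a plane at $w=0$ and $w=1$. The equations $F_j=0$ for the positions of its leaves have only real, nondegenerate solutions. A hole that is a leaf lies in $(0,1)$. A tube that is a leaf lies outside $[0,1]$, next to a tube of the ring. The solution is unique once we know on which side of $[0,1]$ this tube lies.
\end{lem}

\begin{proof}
If the only leaf is a hole, the ring nodes are tubes with charges $c_1$ at $0$ and $c_2$ at $1$, and the hole is at $c_1/(c_1+c_2)$.

Now let a leaf be a tube. Its charge is $c=Q_k$, and the plane is a ceiling. Let $S'$ be the total charge of the ring tubes on it. The inner growth of the ceiling is $S'+c-h=-Q_{2i}<Q_k$, so $S'<h$. If this is the only leaf, we may put the hole at $0$ and the ring tube at $1$, and the leaf is at $h/(h-S')>1$.

In the remaining case the tube is at $x$, the hole is at $y$, and $S'=c_1+c_2$. The equations are
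\begin{equation}\label{two}
\frac{c_1}{x}+\frac{c_2}{x-1}=\frac{h}{x-y},\qquad\frac{c_1}{y}+\frac{c_2}{y-1}=\frac{c}{x-y}.
\end{equation}
Clearing denominators, subtracting and dividing by $x-y$, we get the equivalent system
$$
\frac{S'x-c_1}{h}-\frac{S'y-c_1}{c}=x+y-1,\qquad hx(x-1)-(S'x-c_1)(x-y)=0 .
$$
The first equation gives $y$ as an affine function of $x$, with $y(0)>0$ and $y(1)<1$. The left side of the second is then a quadratic polynomial in $x$, which is negative at $0$ and at $1$. Its leading coefficient is
$$
(h-S')\Big(1-\frac{S'/h}{1+S'/c}\Big)>0 .
$$
So it has two simple real roots, one on each side of $[0,1]$. For the root $x>1$, the first equation of \eqref{two} gives $0<h/(x-y)<h/(x-1)$, so $y<1$, and then the second gives $y>0$. The other root is treated symmetrically.
\end{proof}

By the {\sl configuration} of the limit we mean its planes and catenoids with their incidences, the labels of the ends, the orientation of $a$, the charges, and the positions of the leaves.

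\subsection{Uniqueness near the limit}

Let $\mathcal C\subset\cM$ be the set defined, near $\cF_0$, by fixing the residues and $f$ and allowing $s$ in \eqref{periods} to be complex. By Theorem \ref{isolated} it is a complex curve on which $s$ is finite and open. Near a point of $\cF_0$, its points with real $s\leq s_0$ belong to $\cF_0$. We call a point {\sl simple} if $s$ is injective on $\mathcal C$ near it.

\begin{pro}\label{unique}
Two sequences in $\cF_0$ with the same values $s_n\to0$ and the same limit configuration coincide for large $n$, and their terms are simple.
\end{pro}

\begin{proof}
Write $T$ as a quotient of $\C^*$, so that $a$ is the class of the positive circles around the origin. For the $i$-th plane of the ring, let $\zeta_i$ be the multiple of the coordinate that equals $1$ at its end. We number the planes so that $\zeta_i=t_i\zeta_{i+1}$ with $t_i\to0$. In the limit $w=1/(1-\zeta_i)$, and the ring {\sl enters} the plane at $w=0$ and {\sl leaves} it at $w=1$. Let $x$ be the list of the coordinates $w$ of the ends of the leaves. The $k$ numbers $(t,x)$ determine the pointed torus and tend to $(0,x^0)$.

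The form $dh$ is determined by $(t,x)$, its residues and the charges of the ring. Its partial fraction series on $\C^*$ shows that, in the coordinate $\zeta_i$, it is holomorphic in $(t,x)$ near $(0,x^0)$ and equals $\pm\xi_i$ at $t=0$. All its $k$ zeros lie near the zeros of the forms $\xi_i$.

Let $g_i$ be the one of $g$ and $1/g$ that tends to zero on the $i$-th plane. It vanishes at $\zeta_i=1$ and at the zeros of $dh$ on this plane, and it has poles at the ends of the leaves of this plane. Thus the divisor of $g$ is determined by $(t,x)$ and depends holomorphically on it. Writing $g$ as an infinite product on $\C^*$, we obtain
$$
g_i=\ve_i\,\Gamma_i(\zeta_i;t,x),\qquad\Gamma_i(\zeta_i;0,x)=\xi_i/dw,
$$
where $\ve_i$ is a constant and $\Gamma_i$ is holomorphic in $(t,x)$. The function $\xi_i/dw$ has simple poles at $\zeta_i=0$ and $\infty$. So the identity $g_ig_{i+1}=1$ takes the form $\ve_i\ve_{i+1}=t_iU_i(t,x)$, with $U_i$ holomorphic and nonzero.

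Put $R_i(t,x)=\oint\Gamma_i\,dh$, taken over a fixed small circle around $\zeta_i=0$. By \eqref{virial} and \eqref{sign}, $R_i(0,x^0)\neq0$. From \eqref{periods} and the vanishing of the residues we get the $k$ holomorphic equations
$$
t_i\,U_iR_iR_{i+1}=s^2\quad\text{for each }i,\qquad\mathop{\rm Res}\,\Gamma_i\,dh=0\quad\text{at the end of each leaf}.
$$
At $t=0$ the second group is the system of Lemma \ref{real}. Hence the Jacobian with respect to $(t,x)$ is block triangular and invertible at $(0,x^0)$. So $s$, real or complex, determines $(t,x)$ near $(0,x^0)$. It then determines $dh$ and, by \eqref{periods}, also $g$. The marking is given by the waist of any tube of the ring, which lies in the kernel.
\end{proof}

\subsection{The mirror symmetry}

The reflection $x_2\mapsto-x_2$, together with the reversal of $a$, maps admissible tori to admissible tori and preserves $Q$, $s$, $f$ and the set $\cF_0$. Its fixed points will be called {\sl symmetric}. A symmetric torus has an antiholomorphic involution that fixes each $p_j$ and conjugates $g$ and $dh$. The circles fixed by the involution are its {\sl ovals}, and the ends cut them into {\sl arcs}.

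\begin{defi}{\rm
A symmetric torus is {\sl ordered} if one of its ovals contains the $m$ floors and no other end, and $x_1$ goes from $-\infty$ to $+\infty$ along each arc of this oval.}
\end{defi}

An ordered torus has two ovals, which we orient by their intersection with $a$. Given an arc of each, two invariant simple closed curves through these arcs differ in homology by a multiple of $\sum_{i\leq m}\gamma_{2i-1}$, and no nonzero multiple lies in $K$. So at most one such class equals $a$ modulo $K_0$. The {\sl type} of the torus consists of the cyclic orders of the ends on the ovals and the vertical fluxes of these classes. Among symmetric tori, being ordered is an open and closed condition, and the type is locally constant in $\cF_0$.

\begin{pro}\label{small}
The points of $\cF_0$ with small $s$ are simple, symmetric and ordered. Two of them with the same $s$ and the same type are equal.
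\end{pro}

\begin{proof}
It suffices to argue with sequences for which $s_n\to0$. By Lemma \ref{real}, a sequence and its mirror image have the same limit configuration. So its terms are eventually simple and symmetric, by Proposition \ref{unique}. The ovals converge to the line through the nodes on each plane and to two opposite meridians on each catenoid.

We next find the direction in which the ring crosses a plane. On it $x_1$ is asymptotic to $\Re\,w$, where $dw=\frac12dh/g$ if $g\to0$ and $dw=-\frac12g\,dh$ if $g\to\infty$. In both cases \eqref{periods} gives $\oint_adh^2/dw=-2is$. So, by \eqref{virial},
\begin{equation}\label{shift}
x_1(\text{exit})-x_1(\text{entry})\sim-2\pi e/s .
\end{equation}
By \eqref{sign}, the ring crosses the planes of the storeys from left to right, and the plane of the top from right to left. With Lemma \ref{real}, this shows that in each storey the entry tube is to the left of the hole and the exit tube is to its right, and that no other catenoid stands between the hole and either of them.

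Number the storeys in the order of the ring, and follow the arc that comes from $x_1=-\infty$ on the floor of the storey $i+1$. Each time it meets a catenoid, it passes to the other end of that catenoid and reverses its direction.
\begin{itemize}
\item If the entry tube is attached to this floor, the arc meets it first and goes down to the ceiling of the storey $i$. It moves left to the hole, goes down to the floor, and moves right to $+\infty$.
\item If the entry tube is attached to the ceiling, the arc goes up the hole, moves left to that tube, goes up again, and moves right. If it is now on the floor of the storey $i$, it continues to $+\infty$. Otherwise it is on the plane of the top, and it meets the other tube there. It goes down to the ceiling of the storey $i$ and ends as in the first case.
\end{itemize}
So the torus is ordered. The second oval contains the ceilings, in the order of the ring, and the top. If the top is the end of a leaf, it comes just before or just after the ceiling on which the leaf stands, according as the leaf is on the side of the entry or of the exit.

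It remains to see that the type determines the limit configuration. It gives the order of the storeys and the place of the top. Since $m\geq2$, there are two consecutive storeys without the top between them. The waist of the tube joining them is one of the classes whose flux is part of the type. Together with the growths, this determines the vertical flux across every gap between storeys. If the top is not in the gap, this flux gives the charge of the tube and tells whether it goes up from a ceiling or down from a floor. Suppose that the top lies between the storeys $i$ and $i+1$, and let $2\pi\phi$ be the upward flux out of the storey $i$, measured before the top. By Lemma \ref{real} there are three possibilities:
\begin{itemize}
\item a leaf stands on the ceiling of $i$, beyond an exit tube, and $\phi>Q_k$;
\item the top is the end of a plane of the ring, and $0<\phi<Q_k$;
\item a leaf stands on the ceiling of $i+1$, before an entry tube, and $\phi<0$.
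\end{itemize}
These exclude each other. So the type determines all the tubes and their charges. The growths give the charges of the holes, and Lemma \ref{real} gives the positions of the leaves. Proposition \ref{unique} completes the proof.
\end{proof}

\begin{teo}\label{sym}
Every admissible torus is symmetric and ordered.
\end{teo}

\begin{proof}
Suppose first that its data are generic, and take $\cF_0$ containing it. We claim that all points of $\cF_0$ are simple. If not, by Lemma \ref{proper} and Proposition \ref{small} there is a nonsimple point $M_*$ with the least value $s_*$ of $s$. Over $(0,s_*)$ the map $s$ is a proper local homeomorphism, so this part of $\cF_0$ is a finite union of disjoint arcs, each mapped onto $(0,s_*)$. Near a simple symmetric point all points of $\cF_0$ are symmetric, since the reflection preserves $s$. Hence each arc consists of symmetric ordered tori of a single type, and different arcs have different types by Proposition \ref{small}.

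Now $s$ is a finite open map of a complex curve and is not injective near $M_*$. So every value close to $s_*$ and different from it is taken at least twice near $M_*$. Thus two of the arcs converge to $M_*$. Then $M_*$ is symmetric and both arcs have its type, a contradiction. The claim is proved, and the same reasoning now shows that all points of $\cF_0$ are symmetric and ordered.

By Theorem \ref{isolated} and Lemma \ref{open}, an arbitrary admissible torus is a limit in $\cM$ of admissible tori with generic data. So it is symmetric and ordered as well.
\end{proof}

\subsection{Embedded tori}

\begin{teo}\label{main}
A complete embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends.
\end{teo}

\begin{proof}
With one end the surface would be a plane, by the maximum principle, and with two it would be a catenoid, by Schoen's theorem \cite{S}. Suppose that it has $k\geq4$ ends. By Proposition \ref{embedded} and Theorem \ref{sym}, it is symmetric and ordered.

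The surface has no periods, so the $m$ arcs of the oval through the floors are disjoint proper curves in one vertical plane, each going from $x_1=-\infty$ to $x_1=+\infty$. Such curves have the same vertical order on the left as on the right, and so do the floors. Hence the arc that starts at the lowest floor also ends there, and the oval contains only one floor. This contradicts $m\geq2$.
\end{proof}

Costa \cite{Co} proved that a complete embedded minimal surface of finite total curvature with genus one and three ends is similar to a member of the one-parameter family of Costa, Hoffman and Meeks, described in \cite{HK}. A complete embedded minimal surface of finite topology is proper \cite{CM}, and it has finite total curvature if it has more than one end \cite{Col}. We obtain:

\begin{cor}
Up to similarity, the Costa--Hoffman--Meeks tori are the only complete embedded minimal surfaces in $\R^3$ of genus one with a finite number $k\geq2$ of ends.
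\end{cor}

\section{Examples}\label{examples}

By \eqref{shift}, the horizontal period around the ring is $-(2\pi/s)\sum e$ to leading order, where the sum is over the planes. The two smallest cases show why three ends are possible and four are not.

\subsection{Three ends}

Take one storey with a hole of charge $-h$, whose ceiling is joined to the plane of the top by two tubes of charge $c$. Then $e=c^2-2hc$ on the ceiling and $e=c^2$ on the top. The sum vanishes for $c=h$, and the growths are then $(-h,-h,2h)$. This is the limit of the Costa--Hoffman--Meeks tori, see \cite{T}.

\subsection{Four ends}

Take two storeys with holes of charges $-h_1$ and $-h_2$, joined by two tubes of charge $c$. Then $\sum e=2c(c-h_1-h_2)$, so the ring can close only if $c=h_1+h_2$. But \eqref{Q} requires $c\leq h_1$ and $c\leq h_2$. When the period closes, each floor crosses its ceiling.

\section{Concluding remarks}\label{remarks}

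\begin{itemize}
\item A Ribaucour transformation in the sense of \cite{MRT} preserves the genus. By \cite{LR} and Theorem \ref{main}, a transform of finite total curvature with genus at most one and four or more ends is never embedded.
\item An embedded surface of genus $\gamma$ with $k$ ends has total curvature $-4\pi(\gamma+k-1)$, see \cite{HK}. Together with \cite{LR,S}, Theorem \ref{main} shows that a complete embedded minimal surface of total curvature $-16\pi$ has genus two and three ends.
\item The conjecture of Hoffman and Meeks remains open for genus two and higher. Section \ref{domains} holds in any genus. What is special to genus one is that the fluxes on the kernel span only a plane, which becomes the plane of symmetry.
\end{itemize}

\end{document}
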